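\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.05in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\G}{\Gamma}
\newcommand{\vt}{\vartheta}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cM}{\mathcal M}
\newcommand{\cW}{\mathcal W}
\newcommand{\sL}{\mathsf L}
\newcommand{\sT}{\mathsf T}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Boussinesq equations and Bolgiano--Obukhov regularity]{H\"older continuous solutions of the Boussinesq equations with Bolgiano--Obukhov regularity}
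\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Any two smooth mean-free states of the two-dimensional inviscid Boussinesq system on the torus are joined by a weak solution with velocity in $C^{3/5-}$ and temperature in $C^{1/5-}$. These are the exponents predicted by Bolgiano and Obukhov, and neither can be increased. The solutions lie above the Onsager exponent and satisfy the kinetic energy balance, but need not conserve the temperature variance.
\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the inviscid Boussinesq system
\begin{equation}\label{e:B}
\begin{cases}
\partial_tv+\dv(v\otimes v)+\nabla p=\theta e_2,\\
\dv v=0,\\
\partial_t\theta+\dv(v\theta)=0,
\end{cases}
\qquad (t,x)\in[0,T]\times\T^2,
\end{equation}
where $\T=\R/2\pi\mathbb Z$ and $e_2=(0,1)$. It describes an ideal fluid with velocity $v$ and pressure $p$, driven by the buoyancy of the temperature $\theta$ that it carries. A continuous pair $(v,\theta)$ is a weak solution if $v$ is weakly divergence free and
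\[
\iint\big(v\cdot\partial_t\varphi+v\otimes v:\nabla\varphi+\theta\varphi_2\big)\,dx\,dt=0,\qquad
\iint\theta\,(\partial_t\phi+v\cdot\nabla\phi)\,dx\,dt=0
\]
for all $\varphi,\phi\in C_c^\infty((0,T)\times\T^2)$ with $\dv\varphi=0$. Smooth solutions satisfy
\begin{equation}\label{e:laws}
\frac{d}{dt}\int\frac{|v|^2}2\,dx=\int\theta v_2\,dx,\qquad \frac d{dt}\int\theta^2\,dx=0.
\end{equation}
If $v\in C^\alpha$ and $\theta\in C^\beta$, the commutator argument of Constantin, E and Titi \cite{CET} gives the first law when $\alpha>\frac13$, and the second under the Obukhov--Corrsin condition $\alpha+2\beta>1$.

For the Euler equations Onsager's exponent $\frac13$ is sharp. The convex integration program of De Lellis and Sz\'ekelyhidi \cite{DS} led to the proof by Isett \cite{I1} in three dimensions, see also \cite{BDSV}, and to the proof by Giri and Radu \cite{GR} in two. Tao and Zhang \cite{TZ} brought the method to the Boussinesq system and found compactly supported solutions in the plane with $v\in C^{1/28-}$ and $\theta\in C^{1/25-}$. Non-conservative periodic solutions with $v,\theta\in C^{1/3-}$ were later obtained by Miao, Nie and Ye \cite{MNY} in three dimensions and by Koley \cite{Ko} in two.

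In these constructions buoyancy is a lower order term at small scales, and the velocity stays below the Onsager exponent. Turbulence driven by buoyancy is expected to behave differently. According to Bolgiano \cite{Bo} and Obukhov \cite{Ob}, it is the variance of $\theta$ that cascades, while buoyancy balances inertia at every scale; see \cite{CMMV} for two-dimensional convection. The increments at distance $\ell$ then satisfy $\delta v\,(\delta\theta)^2\sim\ell$ and $\delta\theta\sim(\delta v)^2/\ell$, so that
\[
\delta v\sim\ell^{3/5},\qquad \delta\theta\sim\ell^{1/5}.
\]
The analogue of Onsager's conjecture for this theory asks for non-conservative solutions with almost this regularity.

Such solutions require convex integration above the exponent $\frac13$. Whether this is possible for the Euler equations was asked by Klainerman \cite{Kl}. Bulut, Huynh and Palasek \cite{BHP} reached $C^{1/2-}$ with an external force. Other methods have recently given non-uniqueness for the unforced planar Euler equations with unbounded vorticity \cite{Ch,Co,HQSZ}. Anomalous dissipation of passive scalars, and its relation to the Obukhov--Corrsin condition, is studied in \cite{AV,BSW,CCS}; there the scalar does not act on the flow. We prove the conjecture for \eqref{e:B}, with no external force.

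\begin{theorem}\label{t:main}
Let $0<\alpha<\frac35$, $0<\beta<\frac15$ and $T>0$. Let $(v^0,\theta^0)$ and $(v^1,\theta^1)$ be smooth pairs on $\T^2$ with zero mean and $\dv v^0=\dv v^1=0$. Then \eqref{e:B} has a weak solution with
\[
v\in C^\alpha([0,T]\times\T^2),\qquad\theta\in C^\beta([0,T]\times\T^2),
\]
which equals $(v^0,\theta^0)$ at $t=0$ and $(v^1,\theta^1)$ at $t=T$.
\end{theorem}

Applying the theorem on two consecutive intervals gives the following.

\begin{corollary}
In the same class there are solutions on $\R\times\T^2$ with compact support in time and $\theta\not\equiv0$. Every smooth mean-free datum has infinitely many global solutions in this class that vanish after any given positive time.
\end{corollary}

Since $\frac35+2\cdot\frac15=1$, Theorem \ref{t:main} becomes false if $\frac35$ or $\frac15$ is replaced by a larger number. Moreover, $(\frac35,\frac15)$ is the last point of the line $\alpha+2\beta=1$ that non-conservative solutions can approach.

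\begin{theorem}\label{t:rigid}
Let $(v,\theta)\in L^\infty_tC^\alpha_x\times L^\infty_tC^\beta_x$ be a weak solution of \eqref{e:B}, where
\[
\frac35<\alpha<1,\qquad \beta>\frac{(1-\alpha)(3-2\alpha)}{3+\alpha}.
\]
Then $\int\theta^2dx$ is constant. The lower bound on $\beta$ is strictly smaller than $\frac{1-\alpha}2$.
\end{theorem}

\begin{remark}
Adding a horizontal variable gives solutions on $\T^3$. We do not treat the endpoint, compact support in space, or the range $\frac13\le\alpha<\frac35$, $\frac15\le\beta<\frac{1-\alpha}2$. We also do not claim that the variance is monotone.
\end{remark}

We close with a few words on the proof. Above the Onsager exponent, the errors of the iteration cannot be used to supply kinetic energy. Our waves are therefore accelerated by their own buoyancy. Their temperature is supplied by the heat flux of finer waves. The main point is that this can be done slowly, over many turnover times. The finer waves are then strongly sheared, and we use the shear to amplify them.

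Several ingredients come from earlier work. Sheared plane waves and their transient growth go back to Kelvin and Orr \cite{Orr}, see also \cite{CC}. Layers of buoyancy-driven waves are used for blow-up in \cite{CLM}. Correlated waves of velocity and temperature are taken from \cite{TZ}. Separating the waves in time and correcting the mean flow follows \cite{CL,GR}. The energy current and its cancellation by cubic terms come from \cite{I2,DK}. Reducing an error to arbitrary order within one stage is an idea of K\"all\'en \cite{Ka}. Lemma \ref{l:traj} is in the spirit of \cite{I3}.

\section{Main proposition and outline of the proof}

We write $z^\perp=(-z_2,z_1)$, $(\nabla v)_{ij}=\partial_jv_i$, $(\dv R)_i=\partial_jR_{ij}$ and $\curl=\nabla^\perp\cdot$. The matrix $\mathbb A$ is defined by $\mathbb Az=z^\perp$, so that $\dv(\psi\mathbb A)=\nabla^\perp\psi$. Stresses need not be symmetric.

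\begin{definition}
A tuple $(v,\theta,R,f,J)$ solves the \emph{Boussinesq-stress system} if, for some $p$,
\begin{equation}\label{e:BS}
\begin{cases}
\partial_tv+\dv(v\otimes v+R)+\nabla p=\theta e_2,\qquad \dv v=0,\\
\partial_t\theta+\dv(v\theta+f)=0,\\
f_2=R:\nabla v+\dv J.
\end{cases}
\end{equation}
Here $v,\theta$ have zero mean and are Lipschitz in $t$, while $R,f,J$ are bounded and measurable in $t$.
\end{definition}

The last equation says that the errors may transport energy but do not create it. For divergence-free $v$ and zero means, the two evolution equations are equivalent to $\cB=0$, where
\[
\cB(v,\theta,R,f)=\big((\partial_t+v\cdot\nabla)\curl v-\partial_1\theta+\curl\dv R,\ (\partial_t+v\cdot\nabla)\theta+\dv f\big).
\]

\subsection{Notation and the main proposition}
We use $\|\cdot\|_0$ for the supremum norm and $[\cdot]_\gamma$ for the spatial H\"older seminorm, uniformly in time. Let $\Pi_\lambda$ be a standard smooth Fourier cutoff that keeps the frequencies below $\lambda/6$ and removes those above $\lambda/3$. Fix
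\[
0<\beta<\tfrac15,\qquad\alpha=\tfrac{1+\beta}2,
\]
and two smooth states as in Theorem \ref{t:main}. A solution of \eqref{e:BS} on $[0,T]$ has \emph{level $\lambda$} if the following hold. First, $1\le T\le\lambda^4$, and all five fields have frequencies at most $\lambda$. Second, $(v,\theta)$ equals $\Pi_\lambda(v^0,\theta^0)$ at $t=0$ and $\Pi_\lambda(v^1,\theta^1)$ at $t=T$. Third,
\begin{equation}\label{e:level}
\begin{gathered}
[v]_{2/3}\le\lambda^{2/3-\alpha},\qquad[\theta]_{1/3}\le\lambda^{1/3-\beta},\\
\|R\|_0\le\lambda^{-2\alpha},\qquad\|f\|_0\le\lambda^{-\alpha-\beta},\qquad\|J\|_0\le\lambda^{-3\alpha}.
\end{gathered}
\end{equation}

\begin{proposition}\label{p:main}
There is $b=b(\beta)>0$ with the following property. Let $0<s\le\frac12$. Let $\lambda$ be large, depending only on $\beta$, $s$ and upper bounds for the $C^n$ norms of the two states, and put $K=\lambda^s$. For every solution $(v,\theta,R,f,J)$ of level $\lambda$ there is a solution $(\tilde v,\tilde\theta,\tilde R,\tilde f,\tilde J)$ of level $K^b\lambda$ with
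\[
\|\tilde v-v\|_0\le K^b\lambda^{-\alpha},\qquad\|\tilde\theta-\theta\|_0\le K^b\lambda^{-\beta}.
\]
\end{proposition}

\subsection{Outline of the proof of Proposition \ref{p:main}}
Consider a plane wave with frequency $1$ and velocity $1$ that is switched on during a time $K^2$. Its temperature has size $K^{-2}$, and creating it takes a heat flux of size $K^{-4}$. We produce this flux by a sequence of short-lived waves, called pulses. Each lasts for a time of about $K$. It is created with frequency $K^{5/2}$, velocity $K^{-3/2}$ and temperature $K^{-5/2}$. The shear of the first wave unwinds it and winds it up again, after which it is removed. In its own units a pulse again has lifetime $K^2$, so the process can be repeated. Each generation multiplies frequency, velocity and temperature by
\[
K^{5/2},\qquad K^{-3/2},\qquad K^{-1/2},
\]
which is the Bolgiano--Obukhov scaling. Where the shear is too weak, we use a different pulse that carries heat horizontally through a fluid at rest.

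One stage contains $m$ generations. Joining them to the previous stage loses a fixed power of $K$, which is harmless when $m$ is large.

Section \ref{s:pre} sets up the calculus of waves. Section \ref{s:pulses} constructs three kinds of pulses, assuming that a wave can be created and removed. Section \ref{s:create} proves this assumption by induction on the number of generations. In Section \ref{s:link} the first generation replaces the errors $R,f,J$. Section \ref{s:prop} completes the proof of Proposition \ref{p:main}. The last two sections prove the theorems.

\section{Preliminaries}\label{s:pre}

\subsection{Units and parameters}
Until the end of Section \ref{s:prop}, the solution of level $\lambda$ is fixed. The integer $m=m(\beta)\geq1$ will be chosen in Section \ref{s:prop}, and
\[
\G=K^{1/(200m)}.
\]
The equations keep their form when length and time are measured in units $\sL$ and $\sT$. The units of $v,\theta,R,f,J$ are then
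\[
\sL/\sT,\qquad \sL/\sT^2,\qquad \sL^2/\sT^2,\qquad \sL^2/\sT^3,\qquad \sL^3/\sT^3 .
\]
Energy densities scale like $R$. The \emph{base units} are $\sL=\lambda^{-1}$ and $\sT=\lambda^{\alpha-1}$. In these units the torus has side $2\pi\lambda$, and all frequencies and all five quantities in \eqref{e:level} are at most $1$.

We cut time into \emph{base intervals}, whose lengths in base units lie between $K^{-1}$ and $2K^{-1}$. On each of them let $a(t,x)$ be the Lagrangian label of the flow of $v$, equal to $x$ at the left endpoint. We always measure $a$ in base units.

\subsection{Functions of several phases}
A \emph{frame} is an algebra $\cA$ of complex functions of $t$ and $X=(a,y_1,\dots,y_i)$, where $y_1,\dots,y_i\in\T$, together with operators $\nabla$ and $D_0$. The functions are smooth in $X$ and bounded and measurable in $t$. From here to the end of Section \ref{s:link}, $\partial_t$ is taken at fixed $X$, and subsets of $X$-space do not depend on time.

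The base frame consists of the functions of $(t,a)$. There $\nabla$ is the gradient in $x$, and $D_0=\partial_t$ is the material derivative of $v$. All other frames are obtained by the following extension. A \emph{phase} is a function $\phi=l\cdot a+\Phi$, with $l$ in the dual lattice of the torus and $\Phi\in\cA$ Lipschitz in $t$. Let $Z$ be the support of a time-independent element of $\cA$. The extended frame $\cA'$ consists of the functions $F(t,X,y)$ that lie in $\cA$ for each $y\in\T$ and do not depend on $y$ when $X\notin Z$. Its operators are
\[
\nabla'=\nabla+\xi\partial_y,\qquad D_0'=D_0+(D_0\phi)\partial_y,\qquad\text{where }\xi=\nabla\phi .
\]
They obey the same commutation rules as $\nabla$ and $D_0$. If the phases are real, substituting them for the variables $y_i$ gives functions of $(t,x)$, and the operators become the usual ones.

We write $\av F$ for the mean in $y$, $QF=F-\av F$, and $\partial_y^{-1}$ for the primitive with zero mean. Note that $QF$ is supported in $Z$ and that $\av{\nabla'F}=\nabla\av F$.

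A \emph{background} is a pair $(\bar v,\bar\theta)$ in $\cA$ with $\dv\bar v=0$. Its material derivative is $D=D_0+(\bar v-v)\cdot\nabla$.

Let $A>0$, possibly depending on $t$. We write $F=O(A)$, respectively $F=O_\sigma(A)$, if
\[
|\partial_X^\gamma F|\le C_{\gamma,\varepsilon}K^\varepsilon A,\qquad\text{respectively}\qquad|\partial_X^\gamma F|\le C_{\gamma,\varepsilon}K^\varepsilon A\,|\sigma|^{1-\varepsilon},
\]
for all multi-indices $\gamma$ and all $\varepsilon\in(0,1)$. In particular $\log K=O(1)$. We write $F=O_{L^1}(A)$ if $F=O(A_1(t))$ with $\int A_1dt\le A$. A vector field such as $\nabla$ or $D-\partial_t$ is $O(A)$ if its coefficients are. The coefficient of $\partial_{y_i}$ is estimated only on the set $Z$ attached to $y_i$, since $\partial_{y_i}F=0$ elsewhere.

All statements hold for large $K$. Their constants depend only on those in the hypotheses and on the fixed parameters. For example, Bernstein's inequality gives in base units
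\begin{equation}\label{e:base}
\nabla v,\ \nabla\theta,\ R,\ f,\ J=O(1),\qquad\nabla a=\Id+O(K^{-1}).
\end{equation}

A real, time-independent function $\sigma$ is \emph{flat} if it is bounded uniformly in $K$ and $\sigma=O_\sigma(1)$. The usual bump $e^{-1/(1-z^2)}\mathbf 1_{|z|<1}$ is flat, and so is a product of flat functions.

We call $F$ \emph{negligible}, and write $F\equiv0$, if $F=O(K^{-N_0})$ for a number $N_0$ that can be prescribed at will. The choice of $N_0$ determines only how many iterations are used below. It does not affect the cutoffs, the time intervals, or the exponents in the other bounds.

\subsection{Approximate fixed points}
Each construction starts from data (phases, background, waves, controls) and from fixed real quantities (cutoffs, intervals, units, lattice vectors and explicit leading terms). It uses finitely many sums, products, derivatives, integrals and fixed linear operators. It also uses reciprocals and square roots of functions that lie within relative distance $O(\G^{-1})$ of a fixed real function without zeros. Hence the result depends holomorphically on the data, and real data give real results. All estimates are proved for complex data, with the convention $|\xi|^2=\xi\cdot\xi$. This lets us avoid estimating differences.

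\begin{lemma}\label{l:fix}
Let $\mathcal F$ and $\mathcal H$ be holomorphic maps on a linear space of tuples of functions. Suppose that $u=O(1)$ implies $\mathcal F(u)=O(\G^{-1})$ and $\mathcal H(u)=O(A)$. Then the iterates $u_n=\mathcal F^n(0)$ satisfy
\[
u_{n+1}-u_n=O(\G^{-n-1}),\qquad\mathcal H(u_{n+1})-\mathcal H(u_n)=O(A\G^{-n-1}).
\]
\end{lemma}

\begin{proof}
The first bound is clear for $n=0$. Assume it for $n$. Then $u_n+z\G^{n+1}(u_{n+1}-u_n)=O(1)$, uniformly for complex $|z|\le2$. Apply $\mathcal H$ and use Cauchy's estimate between $z=0$ and $z=\G^{-n-1}$. This gives the second bound. Taking $\mathcal H=\mathcal F$ gives the first bound for $n+1$.
\end{proof}

We use the lemma to find $U$, and a time-independent control $c$, such that
\begin{equation}\label{e:shoot}
\partial_tU\equiv\mathcal N(U,c),\qquad U(t_0)=0,\qquad\mathcal C(U,c)\equiv0,
\end{equation}
where $\mathcal N$ is bounded by a power of $K$. We prescribe \emph{trial bounds} for the components of $U$. Assuming these and $c=O(1)$, we check two facts:
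\begin{enumerate}
\item the update $\int_{t_0}^t\mathcal N$ satisfies the trial bounds with an extra factor $\G^{-1}$;
\item after a linear normalization, $\mathcal C=c-c_0+O(\G^{-1})$, with $c_0=O(1)$ independent of $U$ and $c$.
\end{enumerate}
Then the lemma applies to $(U,c-c_0)\mapsto(\int\mathcal N,\,c-c_0-\mathcal C)$, and a high iterate solves \eqref{e:shoot}. Updated components may be inserted in the remaining equations and in $\mathcal C$. We always update the temperature first and insert it in the main buoyancy term.

We also use a simpler remark. If a polynomially bounded $F$ satisfies $F\equiv F_0+\mathcal LF$, where the linear operator $\mathcal L$ gains a factor $\G^{-1}$, then repeated substitution shows that $F$ obeys the bound of $F_0$.

\begin{lemma}[Phases]\label{l:phase}
Suppose that $\nabla=O(\nu)$ and $D-\partial_t=O(\G^{-1}/|I|)$ on an interval $I$. Let $t_0\in I$ and $\xi_*\in\R^2$ with $|\xi_*|\ge\nu$. There is a phase with $D\phi\equiv0$ and $\xi(t_0)=\xi_*+O(|\xi_*|/K)$. With $Y=\xi^\perp\cdot\nabla$,
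\begin{equation}\label{e:xi}
D\xi\equiv-(\nabla\bar v)^T\xi,\qquad DY\equiv YD .
\end{equation}
If moreover $\nabla\bar v=O(\delta/|I|)$ on a set $Z$, with $K^{-1}\le\delta\le\G^{-1}$, then $\xi=\xi_*+O(\delta|\xi_*|)$ on $Z$.
\end{lemma}

\begin{proof}
In base units the dual lattice has spacing $\lambda^{-1}\le K^{-2}$, and $\nu^{-1}=O(1)$. Take the lattice vector $l$ nearest to $\xi_*$. Solve $\partial_t\Phi\equiv-(D-\partial_t)(l\cdot a+\Phi)$ with $\Phi(t_0)=0$ by Lemma \ref{l:fix}. The value of $\xi(t_0)$ follows from \eqref{e:base}. Differentiating $D\phi\equiv0$ gives the equation for $\xi$. Since $\nabla\bar v$ is trace free, it can be written as $D\xi^\perp\equiv Y\bar v$, which is the second identity. The last claim follows by repeated substitution in the integrated equation for $\xi-\xi_*$.
\end{proof}

\subsection{Waves and packets}
Extend $\cA$ by such a phase and a set $Z$. Suppose that $\xi=O(\Lambda)$ and $|\xi|^{-2}=O(\Lambda^{-2})$ on $Z$, where $\Lambda=\Lambda(t)\ge\G\nu$. On functions with zero mean in $y$, a finite Neumann series inverts $\Delta'=\nabla'\cdot\nabla'$ up to negligible errors. We denote it by $\Delta'^{-1}$. It differs from $|\xi|^{-2}\partial_y^{-2}$ by an operator of size $O(\nu\Lambda^{-3})$.

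A \emph{wave} is a pair $U=(\omega,\vt)$ in $\cA'$ with zero mean in $y$. We put
\[
\psi=\Delta'^{-1}\omega,\qquad w=\nabla'^\perp\psi,\qquad\psi^0=|\xi|^{-2}\partial_y^{-2}\omega .
\]
The pair $(\bar v+w,\bar\theta+\vt)$ is a background in $\cA'$, with material derivative $D'$. Note that $\xi\cdot w=-Y\psi$. So if $\omega=O(\Lambda A)$, then
\begin{equation}\label{e:w}
w=\xi^\perp\psi^0_y+O(\nu A/\Lambda)=O(A),\qquad\xi\cdot w=O(\nu A),\qquad D'-D=O(\nu A).
\end{equation}
The \emph{residual} $\cW=(\cW_1,\cW_2)$ of the wave is
\begin{align*}
\cW_1(U)&=D\omega-\partial_1'\vt+w\cdot\nabla\curl\bar v+Q(w\cdot\nabla'\omega),\\
\cW_2(U)&=D\vt+w\cdot\nabla\bar\theta+Q(w\cdot\nabla'\vt).
\end{align*}

The next definition describes a whole hierarchy of waves through its effect on the background.

\begin{definition}\label{d:packet}
A \emph{packet} over $(\bar v,\bar\theta)$ on an interval $I$ has \emph{means} $M=(R,f,E,J)$ in $\cA$ such that
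\begin{equation}\label{e:en}
f_2\equiv DE+R:\nabla\bar v+\dv J .
\end{equation}
For real data it also has a perturbation $(w^\sharp,\vt^\sharp)$ and \emph{remainders} $R^\sharp,f^\sharp,J^\sharp$. These are functions of $(t,x)$, $w^\sharp$ is the perpendicular gradient of a periodic function, and
\begin{equation}\label{e:packet}
\cB(\bar v+w^\sharp,\bar\theta+\vt^\sharp,R^\sharp,f^\sharp)\equiv\cB(\bar v,\bar\theta,R,f),\qquad
f^\sharp_2\equiv R^\sharp:\nabla(\bar v+w^\sharp)+\dv J^\sharp .
\end{equation}
The functions $w^\sharp,\vt^\sharp,E$ are piecewise Lipschitz in $t$, with negligible jumps and negligible values at the ends of $I$. Time derivatives are taken between the jumps.
\end{definition}

Packets on disjoint intervals, extended by zero, combine into one packet. Until Section \ref{s:link}, the letters $R,f,J$ denote the means of a packet.

\begin{lemma}\label{l:add}
Let $U$ be a wave with negligible jumps and end values and with polynomially bounded time derivative. Suppose that a packet over $(\bar v+w,\bar\theta+\vt)$ has means $M'$ with
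\begin{equation}\label{e:wave}
\cW(U)+Q\big(\curl'\dv'R',\ \dv'f'\big)\equiv0 .
\end{equation}
Adding $(w,\vt)$ to its perturbation gives a packet over $(\bar v,\bar\theta)$ with the same remainders and with means
\begin{gather*}
R=\av{w\otimes w+R'},\qquad f=\av{\vt w+f'},\qquad E=\av{\tfrac12|w|^2+E'},\\
J=\av{(\tfrac12|w|^2+p+E')w+R'^Tw+J'},
\end{gather*}
where $p=\Delta'^{-1}\big(\partial_2'\vt-2\partial_i'w_j\partial_j\bar v_i-Q\dv'\dv'(w\otimes w+R')\big)$.
\end{lemma}

\begin{proof}
By \eqref{e:wave}, $\cB(\bar v+w,\bar\theta+\vt,R',f')$ agrees with its mean in $y$ up to a negligible error. That mean is $\equiv\cB(\bar v,\bar\theta,R,f)$, which proves \eqref{e:packet}. Next,
\[
Dw+w\cdot\nabla\bar v+Q\dv'(w\otimes w+R')+\nabla'p-\vt e_2
\]
has zero mean in $y$, negligible curl by \eqref{e:wave}, and negligible divergence by the choice of $p$. Hence it is negligible. Multiplying by $w$ and averaging, we get
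\[
\av{\vt w_2}\equiv D\av{\tfrac12|w|^2}+\av{w\otimes w}:\nabla\bar v+\dv\av{(\tfrac12|w|^2+p)w+R'^Tw}-\av{R':\nabla'w}.
\]
Adding the mean of \eqref{e:en} for $M'$ gives \eqref{e:en} for $M$.
\end{proof}

\section{The construction of pulses}\label{s:pulses}

In this section the units are such that the background satisfies
\begin{equation}\label{e:H}
\nabla,\ D-\partial_t,\ \nabla\bar\theta=O(1),\qquad\nabla\bar v=O(K).
\end{equation}
A \emph{profile} is a flat function $P(y)$ with zero mean, normalized so that $V=\partial_y^{-1}P$ has $\av{V^2}=1$. We fix two profiles. Each is a multiple of the difference of two translates of a narrow bump. For the first the shift is $\pi/2$, so that $\mu_3=\frac12\av{V^3}\neq0$. For the second it is $\pi$, so that $P(y+\pi)=-P(y)$. We also fix $\eta\in C_c^\infty(-1,1)$ with $0\le\eta\le1$ and $\eta=1$ on $[-\frac12,\frac12]$, and put $I_n=\int\eta^n$.

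The following proposition says that finer waves can supply any temperature residual of size $O(1)$.

\begin{proposition}\label{p:create}
Assume \eqref{e:H} on an interval $I\subset[-1,1]$ of length at least $\frac12$. Let $\chi$ be flat, $Z=\supp\chi$ and $\sigma=\chi P(y)$. Let $\phi$ be a phase with $D\phi\equiv0$ such that, on $Z$,
\[
\xi=K^2(rn^0+O(\G^{-1})),\qquad\partial_t\xi=O(K^2).
\]
Here $r$ is a fixed real function with $r^{\pm1}=O(1)$, and $n^0$ is a constant unit vector with $|n^0_1|\ge\frac13$. Let $U^*$ be a wave with
\begin{gather*}
\omega^*=K^2\eta\,(\sigma+O_\sigma(\G^{-1}))+O(K),\qquad\partial_t\omega^*=O(K^2),\qquad\vt^*=O(1),\\
\cW_1(U^*)=O(K),\qquad\cW_2(U^*)=O(1).
\end{gather*}
Then there are a wave $U'$ with negligible jumps and end values, and a packet with means $M'$, such that \eqref{e:wave} holds for $U=U^*+U'$ and
\[
\omega'=O(K),\qquad\vt',\ M'=O(K^{-1/2}).
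\]
\end{proposition}

Section \ref{s:create} gives one construction for each \emph{depth} $j=0,\dots,m$, the depth being the number of generations in the packet. Here we assume the construction of depth $j$, and call the resulting packets \emph{pulses of depth $j$}.

\subsection{The model equations}
Put $[F,G]=F_y\,YG-G_y\,YF$ and
\[
\cM_1(U)=D\omega-\xi_1\vt_y+[\psi^0,\omega],\qquad\cM_2(U)=D\vt+\psi^0_y\,Y\bar\theta+Q[\psi^0,\vt].
\]
No projection is needed in $\cM_1$, because $\av{[\psi^0,\omega]}=Y\av{\psi^0_y\omega}=0$.

\begin{lemma}\label{l:model}
Assume \eqref{e:H} and $\Lambda=K^2/h$ with $\frac12\le h(t)\le K$. If $\omega=O(K^2)$ and $\vt=O(1)$, then
\[
w=\xi^\perp\psi^0_y+O(h/K)=O(h),\qquad\cW_1-\cM_1=O(Kh),\qquad\cW_2-\cM_2=O(h/K).
\]
If also $R'=O(K^{-1/2})$, the pressure in Lemma \ref{l:add} is $O(h^2K^{-1/2})$.
\end{lemma}

\begin{proof}
We have $\psi^0=O(h^2K^{-2})$, $\psi-\psi^0=O(h^3K^{-4})$ and $Y=O(K^2/h)$. The first three bounds follow from \eqref{e:w}, from $w\cdot\nabla\curl\bar v=O(Kh)$, and from
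\[
w\cdot\nabla'F=[\psi,F]+\nabla^\perp\psi\cdot\nabla F .
\]
Since $\xi\cdot w=O(h)$, we have $\dv'\dv'(w\otimes w)=O(\Lambda h^2)$. Therefore $p=O(\Lambda^{-1}(1+Kh+h^2)+K^{-1/2})$.
\end{proof}

\subsection{Plane pulses}
The first pulse lives where the background is almost undeformed.

\begin{lemma}\label{l:plane}
Assume \eqref{e:H} on $[-1,1]$. Let $\chi$ be flat and $K^{-1/2}\le\delta\le\G^{-1}$. Suppose that $D-\partial_t=O(\delta)$ everywhere and that $\nabla\bar v=O(\delta)$ on $Z=\supp\chi$. Let $k$ be a unit vector with $|k_2|\ge\frac13$. Let $A=\chi(1+c/\G)$, with $c=O(1)$ independent of $t$. Then there is a packet with $E=O(1)$ and
\begin{gather*}
R=\eta^2A^2\,k\otimes k+O(\delta),\qquad J=\mu_3\eta^3A^3k+O(\delta),\\
f=\frac k{k_2}\big(\eta\eta'A^2+\mu_3\eta^3\,k\cdot\nabla A^3\big)+O(\delta).
\end{gather*}
\end{lemma}

\begin{proof}
Use the first profile, and Lemma \ref{l:phase} with $\xi_*=-K^2k^\perp$. On $Z$ we have $\xi^\perp=K^2(k+O(\delta))$, $\xi_1=K^2(k_2+O(\delta))$ and $D\xi=O(K^2)$. Solve $D\tilde A\equiv0$ with $\tilde A(0)=A$. Every iterate is $A+O_\chi(\delta)$.

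Let $\hat\omega=K^2\tilde AP$ and $\hat\psi=|\xi|^{-2}\partial_y^{-2}\hat\omega$. Define $U^*$ by
\[
\omega^*=\eta\hat\omega,\qquad\xi_1\vt^*_y=\eta'\hat\omega+\eta^2[\hat\psi,\hat\omega].
\]
Then $\cM_1(U^*)\equiv0$. Both $\vt^*$ and $D\vt^*$ are $O(1)$, since $D\hat\omega\equiv0$ and $DY\equiv YD$. By Lemma \ref{l:model} with $h=1$, the hypotheses of Proposition \ref{p:create} hold. Lemma \ref{l:add} now gives the packet.

To compute its means, put $\Psi=\partial_y^{-2}P$. The corrected wave satisfies
\[
w=\eta AVk+O(\delta),\qquad k_2\vt_y=\eta'AP+\eta^2A(k\cdot\nabla A)(VP-P'\Psi)+O(\delta),
\]
and $p,M'=O(\delta)$. This gives $R$, $E$ and $J$. The formula for $f$ follows from $\av{V\vt}=-\av{\Psi\vt_y}$ and
\[
\av{\Psi P}=-1,\qquad\av{\Psi VP}=-\mu_3,\qquad\av{\Psi^2P'}=2\mu_3 .\qedhere
\]
\end{proof}

\subsection{Flux pulses}
The time integral of the flux of a plane pulse is a divergence at leading order. To obtain an arbitrary horizontal flux, we use plane pulses to start and stop a horizontal wave.

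\begin{lemma}\label{l:flux}
Let $\chi,\tilde\chi$ be flat, with $\tilde\chi=1$ on $Z=\supp\chi$. Suppose that on $I=[0,\G^{10}]$
\[
\nabla,\ D-\partial_t,\ \nabla\bar\theta=O(\G^{-50}),\qquad\nabla\bar v=O(K),\qquad\nabla\bar v=O(\G^{-50})\ \text{ on }\supp\tilde\chi .
\]
For every time-independent $c=O(1)$ there is a packet with
\[
M=O(1),\qquad f=O_{L^1}(\G^2),\qquad\int_If\,dt=\G^2\big(\chi^2c\,e_1+O(\G^{-1})\big).
\]
\end{lemma}

\begin{proof}
Take a phase with $\xi=\G^{-2}(e_2+O(\G^{-40}))$ on $Z$. We look for a wave that starts from zero, with trial bounds $\omega=O(\G^{-4})$ and $\vt=O(1)$. By \eqref{e:w},
\[
w=-\G^2\partial_y^{-1}\omega\,e_1+O(\G^{-40}).
\]
The background $(\bar v+w,\bar\theta+\vt)$ satisfies the hypotheses of Lemma \ref{l:plane} with the cutoff $\tilde\chi$ and $\delta=\G^{-4}$. Over it we place a pair of plane pulses in $[0,4]$ and another pair in $[\G^{10}-4,\G^{10}]$. In each pair the directions are $k=\pm(1,1)/\sqrt2$, and the controls $c^\pm=O(1)$ have zero mean in $y$. Equation \eqref{e:wave} reads
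\[
\partial_t\omega=\G^{-4}\partial_y^2R'_{12}+O(\G^{-40}),\qquad\partial_t\vt=-\G^{-2}\partial_yf'_2+O(\G^{-40}).
\]
During the pulses $\partial_yR'=O(\G^{-1})$ and $f'=O(1)$. So the updates are $O(\G^{-5})$ and $O(\G^{-2})$, as required.

By Lemma \ref{l:plane} and $\int\eta\eta'=0$, one pair changes $\omega$ and $\vt$ by
\[
\G^{-5}\big(I_2\,\partial_y^2(c^++c^-)+O(\G^{-1})\big)\quad\text{and}\quad
-\G^{-5}\Big(\frac{3\mu_3I_3}{\sqrt2}\,\partial_y^2(c^+-c^-)+O(\G^{-1})\Big).
\]
The leading terms are an invertible linear function of $(c^+,c^-)$. Choose the first pair so that they equal $\G^{-5}\chi\cos y$ and $-2\G^{-5}\chi c\sin y$. Determine the second pair by \eqref{e:shoot}, with the constraint that the wave be negligible at the final time.

Lemma \ref{l:add} gives a packet with $M=O(1)$. Between the two pairs its flux is $\av{\vt w}=\G^{-8}(\chi^2c\,e_1+O(\G^{-1}))$. Integration over $I$ finishes the proof.
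\end{proof}

\subsection{Sheared pulses}
The third pulse lives in a strong shear. It is the source of the gain in regularity.

\begin{lemma}\label{l:orr}
Let $\chi$ be flat, $Z=\supp\chi$ and $\G^2\le\kappa\le K$. Suppose that on $[-1,1]$
\[
\nabla=O(K^{-1/2}),\qquad D-\partial_t=O(\G^{-2}K^{-1}),\qquad\nabla\bar\theta=O(\G^{-2}),\qquad\nabla\bar v=O(K),
\]
and that on $Z$
\[
\nabla\bar v=S\,n^\perp\otimes n+B,\qquad B=O(\G^{-2}),\qquad n\cdot Bn^\perp=O(\G^{-2}K^{-1}).
\]
Here $S$ and $n$ do not depend on $t$, and
\[
|n|^2=1,\qquad n=n^0+O(\G^{-1}),\qquad S=\kappa(\varsigma+O(\G^{-1})).
\]
The vector $n^0$ is as in Proposition \ref{p:create}, and $\varsigma=O(1)$ is a fixed real function with $e^{-1}\le|\varsigma|\le e$. Put $h=\kappa(1+\kappa^2t^2)^{-1/2}$. For every time-independent $c=O(1)$ there is a packet with
\[
f=O(h),\qquad R,E=O(h^2),\qquad J=O(h^3).
\]
Outside $Z$ we have $M=O(K^{-1/2})$, and on $Z$
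\begin{equation}\label{e:orr}
\int n\cdot f\,dt=\G^{-1}\chi^2c+O(\G^{-2}),\qquad\int n^\perp\cdot Rn\,dt=O(1).
\end{equation}
\end{lemma}

Note that $\int h$ and $\int|t|h^2$ are $O(1)$, while $\int h^2$ has size $\kappa$. The second estimate in \eqref{e:orr} is therefore a cancellation.

\begin{proof}
We use the second profile and put $\sigma=\chi P$.

\emph{Step 1. The phase.} Apply Lemma \ref{l:phase} with $t_0=0$ and $\xi_*=K^2\kappa^{-1}(n^0)^\perp$. On $Z$ write $\xi=\mathsf p\,n+\mathsf q\,n^\perp$. The initial values are $\mathsf p_0=O(K^2/(\kappa\G))$ and $\mathsf q_0=K^2\kappa^{-1}(1+O(\G^{-1}))$. By \eqref{e:xi},
\[
\partial_t\mathsf p\equiv-S\mathsf q+O(\G^{-2})(\mathsf p,\mathsf q),\qquad\partial_t\mathsf q\equiv O(\G^{-2})(\mathsf p/K,\mathsf q),
\]
where the symbols $O(\cdot)$ stand for linear operators. Repeated substitution gives $\mathsf q=O(K^2/\kappa)$ and $\mathsf p=O(K^2)$. Hence $\partial_t\xi=O(K^2)$ and $\xi=O(K^2/h)$. One more substitution gives
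\begin{equation}\label{e:pq}
\mathsf q=\mathsf q_0+O(\G^{-2}|t|K^2/\kappa),\qquad\mathsf p=\mathsf p_0-S\mathsf q_0t+O(\G^{-2}|t|K^2/h).
\end{equation}
In particular,
\begin{equation}\label{e:norm}
|\xi|^2=K^4\kappa^{-2}(1+\varsigma^2\kappa^2t^2)(1+O(\G^{-1})),
\end{equation}
so we can take $\Lambda=K^2/h$. For $|t|\ge\frac12$ we have $\xi=K^2(-\varsigma t\,n^0+O(\G^{-1}))$.

\emph{Step 2. The model solution.} Let $c_*=-|\varsigma|c/(\pi\G)$. We solve $\cM(\hat U)\equiv0$ with $\hat\omega(0)=K^2\sigma$ and $\hat\vt_y(0)=c_*\sigma$. Suppose that $K^{-2}\omega$ and $\vt_y$ are $O_\sigma(1)$. Since $Y=O(K^{3/2}/h)$,
\[
K^{-2}[\psi^0,\omega],\ \partial_y[\psi^0,\vt]=O_\sigma(K^{-1/2}h),\qquad\psi^0_{yy}Y\bar\theta=O_\sigma(\G^{-2}h).
\]
Indeed, every term contains $\omega$, $\vt_y$, or a derivative of one of them. The same estimates hold without the weight, so Lemma \ref{l:fix} applies. All the iterates satisfy
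\begin{equation}\label{e:hat}
\hat\omega=K^2(\sigma+O_\sigma(\G^{-1})),\qquad\hat\vt_y=c_*\sigma+O_\sigma(\G^{-2}).
\end{equation}

Let $F^+$ and $F^-$ be the even and odd parts of $F$ under $y\mapsto y+\pi$. The data are odd, and only the brackets mix the two parts. Thus $K^{-2}\hat\omega^+$ and $\hat\vt^+$ are $O(K^{-1/2})$. Each term in the odd part of a bracket has one even factor. It follows that $\partial_t\hat\omega^-=O(K^2+Kh)=O(K^2)$. Since the two parts are orthogonal,
\begin{equation}\label{e:parity}
\av{(\partial_y^{-1}\hat\omega)^2}=K^4\big(\chi^2+O(|t|+K^{-1})\big).
\end{equation}

\emph{Step 3. The wave.} We next solve $\cW(\hat U+\check U)\equiv0$ with $\check U(0)=0$. By Lemma \ref{l:model}, the equations have the form
\[
\partial_t\check\vt=O(h/K),\qquad\partial_t\check\omega=\xi_1\check\vt_y+O(Kh)
\]
under the trial bounds $\check\vt,K^{-2}\check\omega=O(\G/K)$. Hence there is a solution with $\check\vt,K^{-2}\check\omega=O(K^{-1})$.

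On $|t|\le\frac12$ we take $U=\hat U+\check U$ and add no finer waves. On the two remaining intervals we put $\hat\psi=|\xi|^{-2}\partial_y^{-2}\hat\omega$ and
\[
U^*=(\eta\hat\omega,\vt^\circ)+\eta\check U,\qquad\xi_1\vt^\circ_y=\eta\,\xi_1\hat\vt_y+\eta'\hat\omega+(\eta^2-\eta)[\hat\psi,\hat\omega].
\]
There $h$ has size $1$ and $\xi_1^{-1}=O(K^{-2})$. The choice of $\vt^\circ$ gives $\cM_1(\eta\hat\omega,\vt^\circ)\equiv0$, and adding $\eta\check U$ changes $\cM_1$ by $O(K)$. The equations for $\hat U$ and $\check U$, together with $D\xi=O(K^2)$ and $DY\equiv YD$, give $D\omega^*=O(K^2)$ and $\vt^*,D\vt^*=O(1)$. By \eqref{e:hat} and Lemma \ref{l:model}, Proposition \ref{p:create} applies on both intervals. Lemma \ref{l:add} gives the packet, and Lemma \ref{l:model} gives the pointwise bounds. Outside $Z$ only $M'$ contributes.

\emph{Step 4. The integrals.} On $Z$,
\[
w=(\mathsf p\,n^\perp-\mathsf q\,n)|\xi|^{-2}\partial_y^{-1}\omega+O(h/K).
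\]
For $|t|\ge\frac12$ we have $w=O(1)$ and $w\cdot n=O(\kappa^{-1})$. These times contribute $O(\G^{-2})$ and $O(1)$ to the two integrals in \eqref{e:orr}.

Let $|t|\le\frac12$. By \eqref{e:pq}, \eqref{e:norm} and \eqref{e:hat},
\[
n\cdot f=-\frac{\kappa}{1+\varsigma^2\kappa^2t^2}\big(c_*\chi^2+O(\G^{-2})\big)+O(h/K).
\]
The fraction has integral $\pi/|\varsigma|+O(\kappa^{-1})$, which proves the first estimate. By \eqref{e:pq} and \eqref{e:parity}, with $\mathsf p_1=\mathsf p_0-S\mathsf q_0t$,
\[
n^\perp\cdot Rn=-\frac{K^4\chi^2\,\mathsf p_1\mathsf q_0}{(\mathsf p_1^2+\mathsf q_0^2)^2}+O\big(h^2(|t|+K^{-1})\big).
\]
The error has integral $O(1)$. The main term is the time derivative of $-K^4\chi^2/(2S(\mathsf p_1^2+\mathsf q_0^2))$, which is $O(\kappa^{-1})$ at $t=\pm\frac12$.
\end{proof}

\section{Creation and removal of a wave}\label{s:create}

We now prove Proposition \ref{p:create}. Change units by $\sL=\sT=K^{-2}$, so that the wave has frequency and vorticity of size $1$. The hypotheses give
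\begin{equation}\label{e:own}
\begin{gathered}
\nabla,\ D-\partial_t,\ \partial_t\xi,\ \partial_t\omega^*,\ \vt^*=O(K^{-2}),\qquad\nabla\bar v=O(K^{-1}),\\
\cW_1(U^*)=O(K^{-3}),\qquad\nabla\bar\theta,\ \cW_2(U^*)=O(K^{-4}),
\end{gathered}
\end{equation}
where $\xi$ is considered on $Z$ only. We must obtain
\begin{equation}\label{e:goal}
\omega'=O(K^{-1}),\qquad\vt',f'=O(K^{-5/2}),\qquad R',E',J'=O(K^{-1/2}).
\end{equation}

\subsection{Depth zero}
Here the residual is left as an error. Take $U'=0$, $E'=0$ and
\begin{gather*}
R'=-\mathbb A\,\Delta'^{-1}\cW_1(U^*),\qquad f''=-\nabla'\Delta'^{-1}\cW_2(U^*),\qquad d=f''_2-R':\nabla'(\bar v+w^*),\\
f'=f''-\av d\,e_2,\qquad J'=\nabla'\Delta'^{-1}Qd .
\end{gather*}
These functions are $O(K^{-3})$ and satisfy \eqref{e:wave} and \eqref{e:en}. They form a packet with zero perturbation, whose remainders equal its means. This is the only place where remainders are introduced.

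\subsection{The shear on a short interval}
Now suppose that pulses of depth $j-1$ are available. Divide $I$ into intervals $[t_0,t_0+\tau]$ with $K\le\tau\le2K$, and consider one of them. We seek $U'$ with $U'(t_0)=0$ and $U'(t_0+\tau)\equiv0$. The trial bounds for $\omega',\vt'$ are those in \eqref{e:goal}.

Let $U=U^*+U'$. By \eqref{e:w} and \eqref{e:own},
\begin{equation}\label{e:new}
\nabla',\ \nabla'(\bar v+w)=O(1),\qquad D'-\partial_t,\ \nabla'(\bar\theta+\vt)=O(K^{-2}).
\end{equation}
On $Z$ put $\xi^0=\xi(t_0)$ and $n=\xi^0/|\xi^0|$, choosing the square root $|\xi^0|$ close to $r(t_0)$. Then $n=n^0+O(\G^{-1})$ and $\xi=\xi^0+O(K^{-1})$. The function $\sigma_0=\eta(t_0)\sigma$ is flat, and
\begin{equation}\label{e:S}
S:=\omega^*(t_0)=\sigma_0+O_{\sigma_0}(\G^{-1})+O(K^{-1}),\qquad\omega=S+O(K^{-1}).
\end{equation}
We claim that on $Z$
\begin{equation}\label{e:shear}
\nabla'(\bar v+w)=S\,n^\perp\otimes n+B,\qquad B=O(K^{-1}),\qquad n\cdot Bn^\perp=O(K^{-2}).
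\end{equation}
Indeed, $\nabla'w=\omega|\xi|^{-2}\xi^\perp\otimes\xi+O(K^{-2})$, and $\xi\cdot n^\perp=O(K^{-1})$. This treats the contribution of $w$. For that of $\bar v$, we use $(\nabla\bar v)^T\xi\equiv-D\xi=O(K^{-2})$, which gives $(\nabla\bar v)^Tn=O(K^{-2})$.

\subsection{Partition of unity and choice of the pulses}
Normalize the usual bump to a function $\rho$ with $\sum_{i\in\mathbb Z}\rho(z-i)^2=1$. Put $z=\log(K\G^{-4}|\sigma_0|)$ and
\[
\chi_0=\rho(z_+),\qquad\tilde\chi=\rho((z-1)_+),\qquad\chi_i=\rho(z-i)\quad(i\ge1).
\]
Where $z\ge0$, the derivatives of $z$ are $O(1)$, because $\sigma_0$ is flat. So these cutoffs are flat. They belong to $\cA'$, at most $C\log K$ of them are nonzero, and $\sum_{i\ge0}\chi_i^2=1$.

Given a control $c=O(1)$, we place the following pulses one after another over $(\bar v+w,\bar\theta+\vt)$.

For each $i\ge1$ we use a sheared pulse with cutoff $\chi_i$ and control $c$, in the units
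\begin{equation}\label{e:unitsO}
\sL=\G^{-1}K^{-1/2},\qquad\sT=\G^{-2}K .
\end{equation}
By \eqref{e:new}--\eqref{e:shear}, Lemma \ref{l:orr} applies with $\kappa=e^i\G^2$ and $\varsigma=e^{-i}K\G^{-4}\sigma_0$. Here $\kappa\le C\G^{-2}K$. The units of $\int f\,dt$ and $\int R\,dt$ are $\G^2K^{-3}$ and $K^{-2}$.

For $i=0$ we use a flux pulse with cutoffs $\chi_0,\tilde\chi$ and control $c/n^0_1$, in the units
\begin{equation}\label{e:unitsF}
\sT=\G^{-60}K,\qquad\sL=\G^{-1/2}K^{-3/2}\,\sT .
\end{equation}
Lemma \ref{l:flux} applies, since $\nabla'(\bar v+w)=O(\G^4K^{-1})$ on $\supp\tilde\chi$. The units of $\int f\,dt$ and $\int R\,dt$ are now $\G^{-1}K^{-3}$ and $\G^{-61}K^{-2}$.

Together these pulses last for a time $O(\G^{-2}K)$. Their means satisfy the pointwise bounds in \eqref{e:goal}, and
\begin{equation}\label{e:L1}
f'=O_{L^1}(\G^2K^{-3}),\qquad R'=O_{L^1}(\G^{-2}K^{-1}).
\end{equation}
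Summing over $i$, we obtain on $Z$
\begin{equation}\label{e:batch}
\int n\cdot f'\,dt=\G K^{-3}(c+O(\G^{-1})),\qquad\int n^\perp\cdot R'n\,dt=O(K^{-2}).
\end{equation}

\subsection{Determination of the controls}
Put one such group of pulses at each end of $[t_0,t_0+\tau]$, with controls $c^1,c^2$ of zero mean in $y$. Equation \eqref{e:wave} takes the form
\begin{align*}
\partial_t\vt'&=-|\xi^0|\,\partial_y(n\cdot f')+G_2,\\
\partial_t\omega'&=\xi^0_1\vt'_y-|\xi^0|^2\partial_y^2(n^\perp\cdot R'n)+G_1 .
\end{align*}
Let us list the terms in $G_1$ and $G_2$.

The residuals of $U^*$ are $O(K^{-3})$ and $O(K^{-4})$. The terms with $D-\partial_t$ and the transport terms containing $U'$ are $O(K^{-3})$ in $G_1$ and $O(K^{-9/2})$ in $G_2$, by \eqref{e:w} and \eqref{e:own}. Next, $\partial_1'\vt'-\xi^0_1\vt'_y=O(K^{-7/2})$. Finally, replacing $\nabla'$ by $\xi^0\partial_y$ in the terms with $R'$ and $f'$ costs $K^{-1}$ times the bounds \eqref{e:L1}. Therefore
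\[
G_1=O_{L^1}(K^{-2}),\qquad G_2=O_{L^1}(K^{-3}).
\]

By \eqref{e:L1}, the updates satisfy $\vt'=O(\G^2K^{-3})$ and $\omega'=O(\G^{-2}K^{-1})$. This improves the trial bounds by at least $\G^{-1}$. While a group is active, $\vt'$ contributes only $O(\G^2K^{-3}\cdot\G^{-2}K)=O(K^{-2})$ to $\omega'$. Thus \eqref{e:batch} gives
\begin{align*}
\vt'(t_0+\tau)&=-\G K^{-3}\big(|\xi^0|\,\partial_y(c^1+c^2)+O(\G^{-1})\big),\\
\omega'(t_0+\tau)&=-\G K^{-3}\tau\big(\xi^0_1|\xi^0|\,\partial_y^2c^1+O(\G^{-1})\big).
\end{align*}
The leading terms are invertible on functions with zero mean in $y$, since $1/\xi^0_1$ and $1/|\xi^0|$ are $O(1)$ on $Z$. So \eqref{e:shoot} can be solved with $U'(t_0+\tau)\equiv0$. Joining the intervals gives the construction of depth $j$, and Proposition \ref{p:create} is proved. \qed

\section{The construction of the approximate solution}\label{s:link}

We return to base units and to one base interval, written as $[0,\tau]$. The letters $R,f,J$ again denote the given errors, and $\partial_t$ is the material derivative of $v$. We will find a slow correction of $(v,\theta)$ for which the errors are the means of pulses of depth $m$.

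\subsection{Two lemmas}
Let $\mathcal K$ be the set of the eight unit vectors with $k_2^2\in\{\frac18,\frac38\}$. Put
\[
\mathbb M(k)=k\otimes k+\frac{e_2\otimes k}{2k_2}=\begin{pmatrix}k_1^2&k_1k_2\\k_1k_2+\frac{k_1}{2k_2}&k_2^2+\frac12\end{pmatrix}.
\]

\begin{lemma}[Geometric lemma]\label{l:geo}
We have $\sum_{\mathcal K}\mathbb M(k)=6\,\Id$ and $\sum_{\mathcal K}k=0$. The map $(c_k)\mapsto(\sum c_k\mathbb M(k),\sum c_kk)$ from $\R^{\mathcal K}$ to $\R^{2\times2}\times\R^2$ is onto.
\end{lemma}

\begin{proof}
The two sums are immediate. Since $\mathbb M$ is even in $k$ and the vectors $k$ span $\R^2$, it suffices to show that the $\mathbb M(k)$ span all matrices. Changing the sign of $k_1$ separates the diagonal from the off-diagonal entries. For each of these parts, the two values of $k_2^2$ give independent matrices.
\end{proof}

The pressure acts at a distance. To control the energy that it exchanges with the large scales, we need to know that $v$ is almost affine in time along trajectories.

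\begin{lemma}\label{l:traj}
On $[0,\tau]$ we have $v=v_{(0)}(a)+t\,v_{(1)}(a)+\hat v$ with $\hat v=O(1)$.
\end{lemma}

\begin{proof}
Let $\mathbb P$ be the Leray projection. The acceleration is
\[
\partial_tv=H-\mathbb P\dv R,\qquad H=\mathbb P(\theta e_2)+(\Id-\mathbb P)\dv(v\otimes v),
\]
and $\mathbb P\dv R=O(1)$. Split $H$ into Littlewood--Paley pieces $H_\mu$, with $\lambda^{-1}\lesssim\mu\lesssim1$. Since $\dv v=0$, there are fixed Schwartz kernels $\mathcal P_1,\mathcal P_2$ such that
\[
H_\mu(x)=\int_{\R^2}\Big(\mu^2\mathcal P_1(\mu(x-x'))\,(\theta(x')-\theta(x))+\mu^3\mathcal P_2(\mu(x-x'))\,(v(x')-v(x))^{\otimes2}\Big)dx' .
\]
From $[v]_{2/3},[\theta]_{1/3}\le1$ we get $\|H_\mu\|_0\lesssim\mu^{-1/3}$. Hence $\nabla H=O(1)$ and $[\partial_tv]_{1/3}\lesssim1$.

Now let both $x$ and $x'$ move with the flow, which preserves area, and differentiate in time. A derivative falling on a kernel costs $\mu|v(x)-v(x')|$, that is, $\mu^{1/3}$. The other terms contain $\partial_t\theta=-\dv f$ or an increment of $\partial_tv$. We obtain
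\[
\|\partial_tH_\mu\|_0\lesssim\mu^{1/3}\mu^{-1/3}+1+\mu\,\mu^{-2/3}\mu^{-1/3}\lesssim1 .
\]
Thus $\|\partial_tH\|_0\lesssim\log\lambda$. Take $v_{(0)}=v(0)$ and $v_{(1)}=H(0)$. Then $\|\hat v\|_0\lesssim\log\lambda$. The derivatives of $\hat v$ are bounded because $\nabla v,\nabla H=O(1)$.
\end{proof}

\subsection{The equations for the correction}
We look for
\[
\bar v=v+u,\qquad u=\nabla^\perp\psi,\qquad\bar\theta=\theta+\dv g,
\]
where $\psi$ and $g$ vanish at $t=0$. The trial bounds are $\psi=O(1)$ and $g=O(\G^5)$. Over this background we place the following pulses of depth $m$, with all cutoffs equal to $1$.

At each end of $[0,\tau]$ we put a group of eight plane pulses, one for each $k\in\mathcal K$. Their controls are $c^1_k$ and $c^2_k$, their units are $\sL=K^{-1}$ and $\sT=\G^{-2}K^{-1}$, and $\delta=K^{-1/2}$. In the middle we put one flux pulse, with control $c^3$ and units $\sL=\G^{-1}K^{-2}$ and $\sT=K^{-2}$. The hypotheses of Lemmas \ref{l:plane} and \ref{l:flux} follow from \eqref{e:base}. Let $M'$ be the means of the resulting packet.

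We want $\cB(\bar v,\bar\theta,R',f')\equiv0$. Write $(\nabla^\perp v)_{ij}=\nabla_j^\perp v_i$. We use the identities
\begin{gather*}
\partial_t\dv g=\dv(\partial_tg-g\cdot\nabla v),\qquad u\cdot\nabla\theta=-\dv(\psi\nabla^\perp\theta),\\
\partial_tu+u\cdot\nabla v=\nabla^\perp\partial_t\psi-2\dv(\psi\nabla^\perp v).
\end{gather*}
They show that it is enough to solve
\begin{equation}\label{e:g}
\partial_tg\equiv g\cdot\nabla v+\psi\nabla^\perp\theta-u\dv g+f-f',\qquad\partial_t\psi\equiv\zeta .
\end{equation}
Here $\zeta$ and $q$ are the functions with zero spatial mean determined by
\begin{gather*}
\dv N=0,\qquad N=\Sigma+\zeta\mathbb A+q\,\Id,\\
\Sigma=R'-R+u\otimes u-e_2\otimes g-2\psi\nabla^\perp v-q_0(t)\Id .
\end{gather*}
We take $q_0=\frac34\G^4\eta^2$ during each of the sixteen plane pulses, where $\eta$ is its time cutoff, and $q_0=0$ otherwise. The maps $\Sigma\mapsto\zeta,q$ are Fourier multipliers of order zero. They preserve bounds of the form $O(A)$, since $\log\lambda=O(1)$.

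By Lemmas \ref{l:plane} and \ref{l:flux}, during a plane pulse the updated $g$ and the corresponding $\Sigma$ are
\begin{equation}\label{e:Sigma}
g=-\G^4\eta^2A^2\frac k{2k_2}+O(1),\qquad\Sigma=\G^4\eta^2\big(A^2\mathbb M(k)-\tfrac34\Id\big)+O(1).
\end{equation}
At all other times both are $O(1)$. Hence $\Sigma,\zeta,q,N=O_{L^1}(\G^2K^{-1})$. The updates $g=O(\G^4)$ and $\psi=O(\G^2K^{-1})$ improve the trial bounds as required.

\subsection{The constraints}
Let $F=\nabla a$, $\ell_1=1-t/\tau$, $\ell_2=t/\tau$, and
\[
J''=(\tfrac12|u|^2+q+E')u+R'^Tu+\psi(\dv R)^\perp+N^T\hat v=O_{L^1}(\G^2K^{-1}).
\]
All time integrals are taken at fixed $a$. We impose
\begin{equation}\label{e:con}
\begin{gathered}
\int_0^\tau\ell_i\,(NF^T-\zeta\mathbb A-q\,\Id)\,dt\equiv0\quad(i=1,2),\\
\int_0^\tau F(J'+J''-J)\,dt\equiv0,\qquad g_1(\tau)\equiv0 .
\end{gathered}
\end{equation}
Recall that $F=\Id+O(K^{-1})$, and that $\ell_i$ varies by $O(\G^{-2})$ during a group. By \eqref{e:Sigma} and Lemmas \ref{l:plane}, \ref{l:flux} and \ref{l:geo}, the left sides of \eqref{e:con} are
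\begin{gather*}
\frac\G K\Big(2I_2\sum_kc^i_k\,\mathbb M(k)+O(\G^{-1})\Big),\\
\frac{\G^3}K\Big(3\mu_3I_3\sum_k(c^1_k+c^2_k)k+O(\G^{-1})\Big),\qquad-c^3+O(\G^{-1}).
\end{gather*}
By Lemma \ref{l:geo}, the leading terms define a surjective linear map with constant coefficients. Restrict the controls to a complement of its kernel. Then \eqref{e:g} and \eqref{e:con} have the form \eqref{e:shoot}, and we fix a real solution.

\begin{lemma}\label{l:end}
We have $\psi(\tau)\equiv0$ and $g(\tau)\equiv0$.
\end{lemma}

\begin{proof}
The flow preserves area, so $\dv W=\dv_a(FW)$ for every vector field $W$. In particular $\dv_a(NF^T)=0$. Applying $\dv_a$ to the first constraint gives
\[
\nabla_a^\perp\int\ell_i\zeta\,dt+\nabla_a\int\ell_iq\,dt\equiv0 .
\]
Both integrals have zero mean, so both are negligible. Consequently
\begin{equation}\label{e:mom}
\psi(\tau)\equiv0,\qquad\int NF^T\,dt\equiv\int t\,NF^T\,dt\equiv0 .
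\end{equation}

It remains to treat $g_2$, for which we use the energy relations. They give
\[
f_2-f'_2\equiv(R-R'):\nabla v-R':\nabla u-\partial_tE'+\dv(J-J'-E'u).
\]
The definition of $N$ and the vorticity equation of $v$ give
\begin{gather*}
N:\nabla v=\zeta\curl v+(R'-R+u\otimes u):\nabla v-g\cdot\nabla v_2,\\
\psi\,\partial_1\theta=\psi\,\partial_t\curl v-u\cdot\dv R-\dv\big(\psi(\dv R)^\perp\big).
\end{gather*}
The correction satisfies $\partial_tu+u\cdot\nabla v+\dv(u\otimes u+R'-R)+\nabla q\equiv e_2\dv g$. Multiplying by $u$ yields
\[
u_2\dv g\equiv\partial_t\tfrac12|u|^2+u\otimes u:\nabla v-R':\nabla u-u\cdot\dv R+\dv\big((\tfrac12|u|^2+q)u+R'^Tu\big).
\]
Insert these four identities in the equation \eqref{e:g} for $g_2$, and use $N:\nabla\hat v=\dv(N^T\hat v)$. The result is
\[
\partial_t\big(g_2-\psi\curl v+\tfrac12|u|^2+E'\big)\equiv-NF^T:\nabla_a(v_{(0)}+t\,v_{(1)})+\dv_a\big(F(J-J'-J'')\big).
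\]
By \eqref{e:mom} and \eqref{e:con}, the right side has negligible integral over $[0,\tau]$. Since $\psi(\tau)$, $u(\tau)$ and the jumps and end values of $E'$ are negligible, so is $g_2(\tau)$.
\end{proof}

\section{Proof of Proposition \ref{p:main}}\label{s:prop}

From now on $\partial_t$ has its usual meaning. Small defects are absorbed by the following lemma.

\begin{lemma}\label{l:defect}
Let $v,\theta,R,f,J$ have frequencies at most $\lambda/3$, where $\dv v=0$ and $v,\theta$ have zero mean. Put $(d_1,d_2)=\cB(v,\theta,R,f)$ and
\[
\hat R=R-\mathbb A\Delta^{-1}d_1,\qquad\hat f=f-\nabla\Delta^{-1}d_2,\qquad d_3=\hat f_2-\hat R:\nabla v-\dv J .
\]
Let $\bar d_3(t)$ be the spatial mean of $d_3$. Then $(v,\theta,\hat R,\hat f-\bar d_3e_2,J+\nabla\Delta^{-1}(d_3-\bar d_3))$ solves \eqref{e:BS} and has frequencies at most $\lambda$.
\end{lemma}

\begin{proof}
The functions $d_1,d_2$ have zero mean, and $\curl\dv(\psi\mathbb A)=\Delta\psi$. The rest is substitution.
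\end{proof}

\begin{proof}[Proof of Proposition \ref{p:main}]
We work in base units. Carry out Section \ref{s:link} on every base interval, and substitute the phases. By \eqref{e:packet}, the tuple
\begin{equation}\label{e:tuple}
(v+u+w^\sharp,\ \theta+\dv g+\vt^\sharp,\ R^\sharp,\ f^\sharp,\ J^\sharp)
\end{equation}
satisfies $\cB\equiv0$ and the last equation of \eqref{e:BS}, up to a negligible error.

\emph{Step 1. Sizes.} Call the pulses of depth $m-i$ the $i$-th generation. A flux pulse has the same generation and the same units as the plane pulses in it. By \eqref{e:unitsO} and \eqref{e:unitsF}, passing to the next generation multiplies $\sL$ by $K^{-5/2}$ and $\sT$ by $K^{-1}$, up to factors between $\G^{-61}$ and $1$. By the choice of $\G$, the units of every pulse of generation $i$ satisfy
\[
K^{-3}\le K^{5i/2}\,\sL\le1,\qquad K^{-3}\le K^i\,\sT\le1 .
\]
In its own units the wave of a pulse has $w=O(K)$, $\vt=O(1)$ and $\nabla'=O(K^2)$. In base units, therefore,
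\[
w=O(K^{4-3i/2}),\qquad\vt=O(K^{6-i/2}),\qquad\nabla'=O(K^{5+5i/2}).
\]
At any time at most two waves of each generation are present. Also $u=O(1)$ and $g=O(\G^5)$. By interpolation, the total changes $\delta v,\delta\theta$ of velocity and temperature satisfy
\begin{equation}\label{e:size1}
\|\delta v\|_0+\|\delta\theta\|_0\le K^7,\qquad[\delta v]_{2/3}\le K^{8+m/6},\qquad[\delta\theta]_{1/3}\le K^{8+m/3}.
\end{equation}
The remainders come from generation $m$, and they are $O(1)$ in its units. Hence
\begin{equation}\label{e:size2}
\|R^\sharp\|_0\le K^{7-3m},\qquad\|f^\sharp\|_0\le K^{10-2m},\qquad\|J^\sharp\|_0\le K^{10-9m/2}.
\end{equation}

\emph{Step 2. Choice of $m$.} Put $b=\frac52m+6$. We have $\alpha<\frac35$ and $\beta<\frac15$, so we can fix $m$ so large that
\begin{gather*}
9+\tfrac m6\le b(\tfrac23-\alpha),\qquad9+\tfrac m3\le b(\tfrac13-\beta),\\
2\alpha b\le3m-8,\qquad(\alpha+\beta)b\le2m-11,\qquad3\alpha b\le\tfrac92m-11 .
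\end{gather*}
By \eqref{e:size1} and \eqref{e:size2}, the tuple \eqref{e:tuple} then satisfies the bounds \eqref{e:level} of level $K^b\lambda$, with room to spare.

\emph{Step 3. Removal of the negligible errors.} By Definition \ref{d:packet} and Lemma \ref{l:end}, the new velocity and temperature have negligible jumps. Their number is bounded by a power of $K$ that does not depend on $N_0$. We subtract the step function that collects these jumps. The values at the two ends of the time interval then differ from the two smooth states by negligible functions, since $\Pi_\lambda$ changes a smooth function by less than any power of $\lambda$. Adding a negligible affine function of $t$ makes them equal to these states. The mean of the temperature is negligible by its equation, and we subtract it.

Now apply $\Pi_{K^b\lambda}$ to all five fields. Their $n$-th spatial derivatives are bounded by $C_nK^{C+(b-1)n}$, with $C$ independent of $n$. The same holds for the time derivatives of the velocity and the temperature. So the projection changes these functions by negligible amounts, in any fixed $C^n$ norm. All the defects in Lemma \ref{l:defect} are therefore negligible. For $N_0$ large enough, that lemma gives a solution of level $K^b\lambda$. The bounds on $\tilde v-v$ and $\tilde\theta-\theta$ follow from \eqref{e:size1}.
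\end{proof}

\section{Proof of Theorem \ref{t:main}}

Let $\alpha',\beta'$ be the exponents in the theorem; we may assume $\alpha'\ge\beta'$. Choose $\beta\in(\beta',\frac15)$ with $\alpha=\frac{1+\beta}2>\alpha'$. Choose $s\le\frac12$ with
\[
0<2sb<\min(\alpha-\alpha',\beta-\beta').
\]

Let $\lambda_0$ be large and $\varepsilon=\lambda_0^{-3}$. The system is invariant under $(v,\theta)\mapsto(\varepsilon v(\varepsilon t,x),\varepsilon^2\theta(\varepsilon t,x))$. It therefore suffices to join the states $(\varepsilon v^i,\varepsilon^2\theta^i)$ on $[0,T/\varepsilon]$. Their $C^n$ norms are bounded uniformly in $\lambda_0$, and $1\le T/\varepsilon\le\lambda_0^4$. Interpolate linearly in time between their images under $\Pi_{\lambda_0}$, and apply Lemma \ref{l:defect} with $R=f=J=0$. The resulting errors are at most $C\varepsilon^2$. Thus we have a solution of level $\lambda_0$.

Proposition \ref{p:main} now gives solutions $(v_n,\theta_n,R_n,f_n,J_n)$ of levels $\lambda_{n+1}=\lambda_n^{1+sb}$. By Bernstein's inequality,
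\[
\|v_{n+1}-v_n\|_{C_tC^{\alpha'}_x}\lesssim\lambda_n^{2sb+\alpha'-\alpha},\qquad\|\theta_{n+1}-\theta_n\|_{C_tC^{\beta'}_x}\lesssim\lambda_n^{2sb+\beta'-\beta}.
\]
Both series converge, while $R_n$ and $f_n$ tend to zero uniformly. The limit $(v,\theta)$ is a weak solution with the required values at both ends.

It remains to check the regularity in time. We have $v\otimes v\in C_tC^{\alpha'}_x$ and $v\theta\in C_tC^{\beta'}_x$. So the Littlewood--Paley pieces at frequency $\mu$ satisfy $\|\partial_tv_\mu\|_0\lesssim\mu^{1-\alpha'}$ and $\|\partial_t\theta_\mu\|_0\lesssim\mu^{1-\beta'}$. Use these bounds for $\mu\le|t-t'|^{-1}$ and the spatial regularity for the other pieces. This gives the same H\"older exponents in time. \qed

\section{Proof of Theorem \ref{t:rigid}}

The lower bound on $\beta$ is less than $\frac15<2\alpha-1$, so we may assume $\beta<2\alpha-1$. Put $\gamma=\frac12(2\alpha+\beta-1)\in(\beta,1)$. For $\varphi\in C_c^\infty(\R^2)$ let $\varphi_\ell=\ell^{-2}\varphi(\cdot/\ell)$. When $\int\varphi=1$, write $F_\ell=\varphi_\ell*F$ and $\tau(F,G)=(FG)_\ell-F_\ell G_\ell$. In this section $\|\cdot\|_2$ is the $L^2$ norm in space and time.

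\emph{Step 1. Horizontal regularity.} We claim that for every $\varphi\in C_c^\infty(\R^2)$
\begin{equation}\label{e:hor}
\|\varphi_\ell*\partial_1\theta\|_2\lesssim\ell^{\gamma-1}.
\end{equation}
By linearity we may assume $\int\varphi=1$. Let $D_\ell=\partial_t+v_\ell\cdot\nabla$. The commutator estimate of \cite{CET} gives
\[
\|D_\ell\curl v_\ell-\partial_1\theta_\ell\|_0\lesssim\ell^{2\alpha-2},\qquad\|D_\ell\partial_1\theta_\ell\|_0\lesssim\ell^{\alpha+\beta-2}.
\]
Multiply the first expression by $\partial_1\theta_\ell$ and integrate by parts in $D_\ell$. Since $\|\curl v_\ell\|_0\lesssim\ell^{\alpha-1}$ and $\|\nabla\theta_\ell\|_0\lesssim\ell^{\beta-1}$, we get $\|\partial_1\theta_\ell\|_2^2\lesssim\ell^{2\alpha+\beta-3}$. This is \eqref{e:hor}.

\emph{Step 2. The flux.} We have
\[
\frac12\frac d{dt}\int\theta_\ell^2\,dx=\int\tau(v,\theta)\cdot\nabla\theta_\ell\,dx .
\]
Let $h=\ell^{1-\gamma+\beta}\ge\ell$. Write $v=v_h+\nabla^\perp\psi$, where $\|\nabla v_h\|_0\lesssim h^{\alpha-1}$ and $\|\nabla\psi\|_0\lesssim h^\alpha$. After one integration by parts, the right side is the integral of
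\[
\tau(v_h,\theta)\cdot\nabla\theta_\ell-\tau(\partial_2\psi,\theta)\,\partial_1\theta_\ell-\tau(\psi,\theta)\,\partial_1\partial_2\theta_\ell-\tau(\psi,\partial_1\theta)\,\partial_2\theta_\ell .
\]
The first term is at most $Ch^{\alpha-1}\ell^{2\beta}$. By \eqref{e:hor}, the second and third have $L^2$ norm at most $Ch^\alpha\ell^{\beta+\gamma-1}=Ch^{\alpha-1}\ell^{2\beta}$.

For the last term write
\[
\partial_1\theta=\partial_1\theta_\ell+\dv G,\qquad G=\int_0^\ell(z\varphi)_r*\partial_1\theta\,dr .
\]
Then $\|G\|_2\lesssim\ell^\gamma$ by \eqref{e:hor}. We also have
\[
\tau(\psi,F)(x)=\int\varphi_\ell(x-x')\,(\psi(x')-\psi_\ell(x))\,F(x')\,dx' .
\]
Integrating by parts in the term with $G$ gives $\|\tau(\psi,\partial_1\theta)\|_2\lesssim h^\alpha\ell^\gamma$. So the last term obeys the same bound as the others.

Finally, $h^{\alpha-1}\ell^{2\beta}$ is the power of $\ell$ with exponent $\frac12\big((3+\alpha)\beta-(1-\alpha)(3-2\alpha)\big)>0$. Letting $\ell\to0$ shows that $\int\theta^2dx$ is constant. \qed

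\end{document}
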